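\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[Exit distributions of hypoelliptic diffusions]{Mutual absolute continuity of exit distributions of hypoelliptic diffusions implies rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the two-phase problem for H\"ormander operators with drift, including kinetic Fokker--Planck operators. Where the exit distributions from two arbitrary disjoint open sets are mutually absolutely continuous, they are carried by intrinsic Lipschitz graphs and are equivalent to the Hausdorff measure of codimension one.
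\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question in potential theory is how much can be learned about a boundary from the way in which a diffusion hits it. Bishop \cite{B2} conjectured that the harmonic measures of two disjoint domains can be mutually absolutely continuous only on a rectifiable set, and this is now a theorem. Here we prove the corresponding statement for every diffusion satisfying H\"ormander's condition. The main example is the Langevin process, in which the noise acts on the velocity and reaches the position only through the drift.

We first fix the setting. Let $X_0,\dots,X_q$, $q\ge1$, be smooth real vector fields in an open set $U\subset\R^n$ which, together with their iterated commutators, span $\R^n$ at every point. With $c$ a smooth real function, put
\[
L=\sum_{i=1}^qX_i^2+X_0+c,\qquad X\vp=(X_1\vp,\dots,X_q\vp).
\]
The \emph{control distance} $d(x,x')$ is the infimum of the $r>0$ for which some absolutely continuous curve $\gamma:[0,1]\to U$ joins $x$ to $x'$ and satisfies $\gamma'=\sum_{i=0}^qa_iX_i$, with $|a_0|\le r^2$ and $|a_i|\le r$ for $i\geq1$. Balls are taken in this distance, $|E|$ is Lebesgue measure, and $\avg_E$ is the Lebesgue average. The Hausdorff measure of codimension one is
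\[
\HH(E)=\lim_{\rho\to0}\,\inf\Bigl\{\sum_i\frac{|B(x_i,r_i)|}{r_i}:\ E\subset\bigcup_iB(x_i,r_i),\ r_i<\rho\Bigr\}.
\]

We call $F\subset U$ a \emph{$\tau$-graph} if there is a linear function $\ell$ on $\R^n$ such that
\[
|X\ell|\ge1\ \text{ on }F,\qquad |\ell(x-x')|\le\tau\,d(x,x')\ \text{ for }x,x'\in F.
\]
A set is \emph{$X$-rectifiable} if, for every $\tau>0$, it is a countable union of $\tau$-graphs. For the Laplacian and small $\tau$, a $\tau$-graph is a subset of a Lipschitz graph. For Kolmogorov's operator $\Delta_v+v\cdot\nabla_x+\partial_t$ in $\R^{1+2q}$,
\[
d\approx|t-t'|^{1/2}+|x-x'-(t-t')v|^{1/3}+|v-v'|
\]
and $\HH$ is comparable to the $(4q+1)$-dimensional Hausdorff measure of $d$. On a small piece of a $\tau$-graph, one component of the velocity is then a function of the remaining variables.

Write $t_\pm=\max(\pm t,0)$. We say that $z$ is a \emph{two-plane point} of a pair of functions $u^+,u^-$ if there are $a^\pm>0$ and a linear $\ell$ with $X\ell(z)\neq0$ such that
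\begin{equation}\label{e:twoplane}
\avg_{x\in B(z,r)}\bigl|u^\pm(x)-a^\pm\ell(x-z)_\pm\bigr|=o(r)\qquad\text{as }r\to0.
\end{equation}
The deviation from this model at a given scale is measured by
\[
\alpha(z,r)=\inf_{\lambda,A}\frac{\int_{B(z,r)}|(1-\lambda)u^+-\lambda u^--A|}{\int_{B(z,r)}(u^++u^-)},
\]
where $0<\lambda<1$ and $A$ is an affine function on $\R^n$. We prove the following.

\begin{theorem}\label{t:main}
Let $u^\pm\in L^1_{\rm loc}(U)$ be nonnegative, with $u^+u^-=0$ a.e. Suppose that $\mu^\pm=Lu^\pm$ are nonnegative Radon measures, and let $\Sigma$ be the set of two-plane points. Then:
\begin{enumerate}
\item[(a)] $\mu^+\perp\mu^-$ on $U\setminus\Sigma$.
\item[(b)] $\Sigma$ is $X$-rectifiable, and $\mu^+$, $\mu^-$ and $\HH$ are mutually absolutely continuous on $\Sigma$.
\item[(c)] For $\HH$-a.e.\ $z\in\Sigma$ there is $r_z>0$ with $\int_0^{r_z}\alpha(z,r)^2\,\frac{dr}r<\infty$.
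\end{enumerate}
\end{theorem}

Consider now the diffusion in $U$ with generator $\sum_{i\ge1}X_i^2+X_0$. Its \emph{exit distribution} from an open set is the law of the point where it first leaves the set, on the event that this happens during its lifetime.

\begin{corollary}\label{c:exit}
Let $\Omega^+,\Omega^-\subset U$ be disjoint open sets, and let $\omega^\pm$ be the exit distributions from $\Omega^\pm$ with starting points $x^\pm\in\Omega^\pm$. There is an $X$-rectifiable Borel set $\Sigma\subset\partial\Omega^+\cap\partial\Omega^-$ such that $\omega^+\perp\omega^-$ off $\Sigma$, while $\omega^+$, $\omega^-$ and $\HH$ are mutually absolutely continuous on $\Sigma$. For each $z\in\Sigma$ there is a linear $\ell$ with $X\ell(z)\ne0$ such that
\begin{equation}\label{e:half}
\bigl|\{x\in B(z,r):\pm\ell(x-z)>0\}\setminus\Omega^\pm\bigr|=o(|B(z,r)|).
\end{equation}
\end{corollary}

Thus $\omega^+\perp\omega^-$ on a Borel set $E$ if and only if $\HH(E\cap\Sigma)=0$. Since \eqref{e:half} leaves no room for a third set, the exit distributions from three disjoint open sets have no common part. For Brownian motion this last fact is Tsirelson's theorem \cite{Ts}.

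The next consequence has no elliptic counterpart.

\begin{corollary}\label{c:langevin}
Let $dx=v\,dt$, $dv=\Phi(x,v)\,dt+\sqrt2\,dW$ in $\R^{2q}$, with $\Phi$ smooth. Let $O^+,O^-\subset\R^q$ be disjoint open sets of positions. Then the exit distributions from $O^+\times\R^q$ and $O^-\times\R^q$ are mutually singular.
\end{corollary}

Our description of $\Sigma$ is in terms of Green functions, and we do not characterize it in terms of $\Omega^\pm$ alone. Rectifiability is not a sufficient condition. Already for the heat equation, surface measure on a parabolic Lipschitz graph is absolutely continuous with respect to caloric measure only when a square Dini condition holds \cite{BEFS}. Part (c) of Theorem \ref{t:main} is a condition of that kind.

For the Laplacian, the planar problem was settled by Bishop \cite{B1}. In higher dimensions, Kenig, Preiss and Toro \cite{KPT} showed that the common part of the two harmonic measures has codimension one in two-sided NTA domains. Azzam, Mourgoglou and Tolsa \cite{AMT} obtained rectifiability for complementary domains with the capacity density condition, and with Volberg they removed these hypotheses \cite{AMTV}.

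\begin{thmA}
If the harmonic measures of two disjoint domains in $\R^n$, $n\ge3$, are mutually absolutely continuous on a Borel set $E$, then $E$ has an $(n-1)$-rectifiable subset of full harmonic measure on which both are equivalent to $(n-1)$-dimensional Hausdorff measure.
\end{thmA}

Outside the elliptic setting, the closest earlier result is due to Mourgoglou and Puliatti \cite{MP}. We state it informally.

\begin{thmB}
Suppose that two disjoint domains in $\R^n\times\R$, $n\ge2$, satisfy suitable regularity and capacity conditions, and that their caloric measures are mutually absolutely continuous on a set $E$ of positive measure. Then the tangent measures are flat almost everywhere on $E$, and both measures have parabolic dimension $n+1$ there.
\end{thmB}

Theorem B does not give rectifiability or absolute continuity with respect to $\HH$. For Kolmogorov's operator, absolute continuity has been studied in Lipschitz graph domains; see Litsg{\aa}rd and Nystr\"om \cite{LN}. We know of no earlier two-phase result for an operator whose drift is needed in the commutators.

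The proof of Theorem A uses the Alt--Caffarelli--Friedman formula and a rectifiability criterion for the Riesz transform. We have neither tool for a general $L$, and we use neither. We do use the device from \cite{KPT,AMT} of gluing $u^+$ and $u^-$, weighted by the Radon--Nikodym derivative, into a function whose blowups solve the equation. We then let the weight vary with the scale. By martingale orthogonality, the resulting errors in the equation are square summable (see Orponen \cite{O} for related square functions of pairs of measures). A Campanato iteration transfers this summability to the distance from two-plane functions. Finally, Theorem \ref{t:crit} shows that square summable errors force the density and the normal to converge. That theorem is a relative of the $\alpha$-number criterion of Azzam, Tolsa and Toro \cite{ATT}. We prove it by integration by parts, so that no parametrization of the boundary is needed.

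\section{Preliminaries}

The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. All arguments are local. Points lie in a fixed compact set, on which constants may depend, and radii are small. Locally $d$ is a metric inducing the usual topology, $|x-x'|\lesssim d(x,x')$, and $|B(x,2r)|\lesssim|B(x,r)|$; see \cite{NSW,BB}.

\subsection{Lifting}
We use the lifting and approximation theorems of Rothschild and Stein \cite{RS}, together with the volume estimates of Nagel, Stein and Wainger \cite{NSW}. A treatment which includes the drift is in \cite[Chapter 10]{BB}.

\begin{theorem}\label{t:RS}
Near any point of $U$ one can add variables $t$ and find H\"ormander vector fields $\wt X_i=X_i+\sum_lc_{il}(x,t)\partial_{t_l}$ in an open subset of some $\R^N$, and a homogeneous group $\G=\R^N$, with the following properties. The group has dilations $D_r$, a homogeneous norm $\|\cdot\|$ and homogeneous dimension $Q\ge3$. Its Lie algebra is generated by left invariant fields $Y_1,\dots,Y_q$ of degree $1$ and $Y_0$ of degree $2$.
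\begin{enumerate}
\item[(i)] There is a frame of commutators $\wt X_{[1]},\dots,\wt X_{[N]}$, beginning with $\wt X_1,\dots,\wt X_q$, such that $\Theta_z(\exp(\sum_j\xi_j\wt X_{[j]})z)=\xi$ defines coordinates near $z$. The map $\Theta_z(\zeta)=-\Theta_\zeta(z)$ is smooth in both variables, and $\wt d(z,\zeta)\approx\|\Theta_z(\zeta)\|$.
\item[(ii)] In the coordinates $\Theta_{z,r}=D_{1/r}\circ\Theta_z$ we have $r\wt X_i=Y_i+O(r)$ for $i\geq 1$, $r^2\wt X_0=Y_0+O(r)$, and $r^{-Q}d\zeta=(J(z)+O(r))\,d\xi$, with $J>0$ smooth. The errors are in $C^\infty_{\rm loc}(\G)$, uniformly in $z$.
\item[(iii)] If $\nu\ge0$ is a Radon measure in $U$, $\wt\nu=\nu\otimes dt$ and $\wt z=(z,t)$, then
\begin{equation}\label{e:fiber}
r^{-Q}\,\wt\nu(\wt B(\wt z,r))\lesssim\frac{\nu(B(z,r))}{|B(z,r)|}\lesssim r^{-Q}\,\wt\nu(\wt B(\wt z,Cr)).
\end{equation}
\end{enumerate}
\end{theorem}

Regarded as functions of $(x,t)$, the $u^\pm$ satisfy $\wt Lu^\pm=\mu^\pm\otimes dt$. \emph{From now until Section \ref{s:down} we work with the lifted fields and omit the tildes.} In particular $|B(z,r)|\approx r^Q$. The rescaled fields in (ii) satisfy H\"ormander's condition uniformly. Hence, for some $\gamma>0$, we have $d/r\lesssim|\xi-\xi'|^\gamma$ on bounded sets in the coordinates $\Theta_{z,r}$.

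We say that $\psi\in C_c^\infty(B)$ is \emph{adapted} to a ball $B$ of radius $r$ if
\[
|\psi|+r|X\psi|+r^2|X_0\psi|+r^2\sum_{i,j\ge1}|X_iX_j\psi|\lesssim1.
\]
Then $\psi$ has Lipschitz constant $\lesssim1/r$ and $|L^*\psi|\lesssim r^{-2}$, where $*$ denotes the transpose. Every ball has an adapted cutoff equal to $1$ on the concentric ball of half the radius.

\subsection{Affine functions}
Let $y^z$ consist of the first $q$ components of $\Theta_z$. A function $A=b+p\cdot y^z$ is called \emph{affine at $z$}, and we set $\|A\|_r=|b|+r|p|$. On $B(z,r)$,
\begin{equation}\label{e:affine}
\avg|A|\approx\sup|A|\approx\|A\|_r,\qquad XA=p+O(r|p|),\qquad|LA|\lesssim|b|+|p|.
\end{equation}
Suppose that the derivatives of $\vp$ of order one and two along $rX_1,\dots,rX_q,r^2X_0$ are bounded on $B(z,r)$. Integration along the curves defining $d$ gives, in that ball,
\begin{equation}\label{e:taylor}
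\vp(\zeta)=\vp(z)+X\vp(z)\cdot y^z(\zeta)+O\bigl(d(z,\zeta)^2/r^2\bigr).
\end{equation}
Applying this at unit scale, we see that affine functions can be \emph{recentred}. If $z'\in B(z,r)$, then on $B(z,r)$ the function $A$ differs by $O(r^2|p|)$ from a function affine at $z'$ with slope $p+O(r|p|)$.

For $\ell=b+e\cdot y^z$ with $|e|=1$ and $|b|\le r$, let $\nu_\ell$ be Euclidean surface measure on $\{\ell=0\}$ divided by $|\nabla\ell|$. In $B(z,r)$,
\begin{equation}\label{e:flat}
X\mathbf 1_{\{\ell>0\}}=(e+O(r))\,\nu_\ell,\qquad L(\ell_\pm)=(1+O(r))\,\nu_\ell+O(1).
\end{equation}
In the coordinates $\Theta_{z,r}$ the set $\{\ell=0\}$ is a hyperplane. Therefore
\begin{equation}\label{e:slab}
\nu_\ell(B(z,r))\lesssim r^{Q-1},\qquad|B(z,r)\cap\{|\ell|\le tr\}|\lesssim t\,r^Q.
\end{equation}
For the same reason, for each $t\in(0,1)$ there is $c_t>0$ such that
\begin{equation}\label{e:lower}
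\nu_\ell(B(\zeta,tr))\ge c_tr^{Q-1}\quad\text{if }\zeta\in B(z,r)\text{ and }|\ell(\zeta)|\le c_tr.
\end{equation}

\subsection{Differentiation of measures}
No doubling property of $\sigma$ is assumed in the next lemma.

\begin{lemma}\label{l:dyadic}
There is $c_0\in(0,1/2)$ with the following property. Let $\sigma$ be a finite measure with compact support, let $0<\kappa<1$, and put $r_k=\kappa^k$ and $s_k=c_0r_k$.
\begin{enumerate}
\item[(a)] If $g\in L^1(\sigma)$, then $\int_{B(z,c_0r)}|g-g(z)|\,d\sigma=o(\sigma(B(z,r/2)))$ for $\sigma$-a.e.\ $z$.
\item[(b)] If $f\in L^\infty(\sigma)$, there are functions $\eta_k\ge0$ with $\sum_k\int\eta_k^2\,d\sigma<\infty$ and numbers $\lambda_{z,k}$ such that
\[
\Bigl|\int\psi\,(f-\lambda_{z,k})\,d\sigma\Bigr|\le\sigma(B(z,r_k/2))\inf_{B(z,s_k)}\eta_k
\]
whenever $\psi$ is supported in $B(z,s_k)$ and is $s_k^{-1}$-Lipschitz.
\end{enumerate}
\end{lemma}

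\begin{proof}
By Hyt\"onen and Kairema \cite{HK}, a doubling metric space has finitely many dyadic systems with the following properties. Each is a nested sequence of Borel partitions, and the cubes of generation $j$ have diameter $\lesssim\rho^j$, for a fixed $\rho<1$. Every ball of radius $s$ lies in a cube of generation $j(s)$ of one of the systems, where $\rho^{j(s)}\approx s$. Choose $c_0$ so that the cube containing $B(z,c_0r)$ lies in $B(z,r/2)$. Then (a) follows from the martingale convergence theorem in each system.

For (b), let $E_j$ be the conditional expectations of a system with respect to $\sigma$, and $\Delta_i=E_{i+1}-E_i$. With $j=j(s_k)$, define
\[
\eta_k=C\sum_{\rm systems}\ \sum_{i\ge j}\rho^{i-j}E_j|\Delta_if|.
\]
Cauchy--Schwarz and orthogonality give $\sum_k\int\eta_k^2\,d\sigma\lesssim\int f^2\,d\sigma$. Let $\lambda_{z,k}$ be the mean of $f$ on the cube containing $B(z,s_k)$. On that cube $f-\lambda_{z,k}=\sum_{i\ge j}\Delta_if$. Each $\Delta_if$ has mean zero on the cubes of generation $i$, on which $\psi$ oscillates by $O(\rho^{i-j})$. This gives the estimate.
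\end{proof}

\section{Square functions and existence of tangents}

Fix $\kappa\le1/100$, keep $s_k=c_0\kappa^k$, and write $B_k(z)=B(z,s_k)$. Two pairs $(z,k)$ and $(z',k')$ are \emph{neighbours} if $k'\in\{k,k+1\}$ and $d(z,z')\le s_k/2$. A prime marks the objects attached to the second pair.

\begin{theorem}\label{t:crit}
Let $\sigma$ be a finite measure, $F$ a compact set, and $\delta_k\downarrow0$. Suppose that for each $z\in F$ and each large $k$ we have numbers $\theta=\theta_{z,k}>0$ and $\ve=\ve_{z,k}\geq s_k$, and a function $\ell=\ell_{z,k}=b+e\cdot y^z$ with $|e|=1$, such that:
\begin{enumerate}
\item[(a)] $\ve\le\delta_k$ and $|b|\le\delta_ks_k$.
\item[(b)] $|\int\psi\,d\sigma-\theta\int\psi\,d\nu_\ell|\lesssim\ve\,\theta s_k^{Q-1}$ for $\psi$ adapted to $B_k(z)$.
\item[(c)] For neighbours, $|\theta'/\theta-1|+|e-e'|+s_k^{-1}\sup_{B_k(z)}|\ell-\ell'|\lesssim\ve+\ve'$.
\item[(d)] $\ve_{z,k}\le\bar\ve_k$ on $B_k(z)$, for functions $\bar\ve_k$ with $\sum_k\int\bar\ve_k^2\,d\sigma<\infty$.
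\end{enumerate}
Then, for $\sigma$-a.e.\ $z\in F$, the vectors $Z_{z,k}=e_{z,k}/\theta_{z,k}$ converge to a nonzero vector as $k\to\infty$.
\end{theorem}

\begin{proof}
Put $h_{z,k}=\mathbf 1_{\{\ell_{z,k}>0\}}$. For large $k$, (a)--(c) and \eqref{e:flat}--\eqref{e:lower} give
\begin{gather}
\sigma(B(z,s_k/10))\approx\sigma(B_k(z))\approx s_k^{Q-1}/|Z_{z,k}|,\label{e:mass}\\
|\langle Xh_{z,k}-Z_{z,k}\,\sigma,\Psi\rangle|\lesssim\ve_{z,k}\,s_k^{Q-1}\label{e:weak}
\end{gather}
for $\R^q$-valued $\Psi$ adapted to $B_k(z)$. For neighbours they give
\begin{equation}\label{e:nb}
|Z-Z'|\lesssim(\ve+\ve')|Z|,\qquad\int_{B_k(z)}|h-h'|\lesssim(\ve+\ve')s_k^Q.
\end{equation}

Let $P_k$ be a maximal $s_k/20$-separated subset of $F$. Choose $\vp_{z,k}\ge0$, $z\in P_k$, adapted to $B(z,s_k/5)$, so that $\chi_k=\sum_z\vp_{z,k}$ is at most $1$ and equals $1$ where $\dist(\cdot,F)\le s_k/20$. Then $\chi_k=1$ near $\supp\chi_{k+1}$. Two of these bumps with intersecting supports, of equal or consecutive levels, belong to neighbours. On $F$ define $\widehat Z_k=\sum_z\vp_{z,k}Z_{z,k}$.

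We claim that for $0<t<1/2$, all large $m$, all $k>m$ and all $z_0\in F$,
\begin{multline}\label{e:key}
\sigma\bigl\{\zeta\in F\cap B(z_0,s_m/10):|\widehat Z_k(\zeta)-Z_{z_0,m}|\ge t|Z_{z_0,m}|\bigr\}\\
\le C_t\int_{B_m(z_0)}\Bigl(\delta_m+\sum_{j\ge m}\bar\ve_j^2+\mathbf 1_{F^c}\Bigr)d\sigma.
\end{multline}

\emph{Step 1: an almost conserved quantity.} Let $0\le\psi_0\le1$ be adapted to $B(z_0,s_m/5)$ and equal to $1$ on $B(z_0,s_m/10)$. Everything below takes place near $\supp\psi_0$, and we discard the bumps whose supports miss this set. At level $m$ we use the single point $z_0$, with $\vp_{z_0,m}=\chi_m=1$. Set $Z_m=Z_{z_0,m}$ and $g_m=h_{z_0,m}$, and for $k>m$ set
\[
Z_k=\sum_z\vp_{z,k}Z_{z,k}+(1-\chi_k)Z_{k-1},\qquad g_k=\sum_z\vp_{z,k}h_{z,k}+(1-\chi_k)g_{k-1}.
\]
Then $Z_k=\widehat Z_k$ on $F\cap\supp\psi_0$.

Let $V(Z)=\phi\bigl(|Z-Z_m|/(t|Z_m|)\bigr)$, where $\phi\ge0$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. For $i\ge1$ we have $|D^iV(Z)|\lesssim|Z|^{-i}$, with constants that from now on depend on $t$. Define
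\[
I_k=\int\psi_0V(Z_k)\,d\sigma+\langle Xg_k-Z_k\sigma,\ \psi_0V'(Z_k)\rangle.
\]
Then $I_m=0$, and $I_{k+1}-I_k=T_1+T_2+T_3$, where
\begin{align*}
T_1&=\langle X(g_{k+1}-g_k),\ \psi_0V'(Z_k)\rangle,\\
T_2&=\langle Xg_{k+1}-Z_{k+1}\sigma,\ \psi_0(V'(Z_{k+1})-V'(Z_k))\rangle,\\
T_3&=\int\psi_0\bigl[V(Z_{k+1})-V(Z_k)-V'(Z_k)\cdot(Z_{k+1}-Z_k)\bigr]d\sigma.
\end{align*}
We split each term into a sum over $z\in P_{k+1}$, using
\[
g_{k+1}-g_k=\sum_z\vp_{z,k+1}(h_{z,k+1}-g_k),\qquad Z_{k+1}-Z_k=\sum_z\vp_{z,k+1}(Z_{z,k+1}-Z_k).
\]

Fix $z$ and abbreviate $s=s_{k+1}$, $B=B_{k+1}(z)$, $Z=Z_{z,k+1}$. Let $\ve_*$ be the sum of the numbers $\ve$ attached to the boundedly many bumps of levels $k$ and $k+1$ whose supports meet $\supp\vp_{z,k+1}$. On that support, $Z_k,Z_{k+1},g_k,g_{k+1}$ are convex combinations of the data attached to those bumps. By \eqref{e:nb}, $Z_k-Z$ and $Z_{k+1}-Z$ are $O(\ve_*|Z|)$ there, with the corresponding bounds for derivatives at scale $s$. Likewise $g_k$ and $g_{k+1}$ are within $O(\ve_*s^Q)$ of $h_{z,k+1}$ in $L^1$.

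In $T_1$ we move $X$ onto the test function. By \eqref{e:mass}, the contribution of $z$ is at most a constant times
\[
\ve_*s^Q\Bigl(\frac{\ve_*}s+\frac1{s_m}\Bigr)\frac1{|Z|}\lesssim\Bigl(\ve_*^2+\delta_m\frac s{s_m}\Bigr)\sigma(B).
\]
In $T_2$ the test function corresponding to $z$ is
\[
\psi_0\,\vp_{z,k+1}\int_0^1V''\bigl(Z_k+\tau(Z_{k+1}-Z_k)\bigr)\,d\tau\ (Z-Z_k).
\]
This is $\ve_*/|Z|$ times a function adapted to $B$. By \eqref{e:weak} and the bounds above, it contributes $O(\ve_*^2\sigma(B))$. Taylor's formula gives the same bound for $T_3$. The balls of each level have bounded overlap and lie in $B_m(z_0)$. Summing and using (d), we obtain
\begin{equation}\label{e:I}
|I_k|\lesssim\int_{B_m(z_0)}\Bigl(\delta_m+\sum_{j\ge m}\bar\ve_j^2\Bigr)d\sigma.
\end{equation}

\emph{Step 2: the second term of $I_k$.} Insert in its test function the partition
\[
1=\chi_k+\sum_{j=m}^{k-1}\chi_j(1-\chi_{j+1}).
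\]
As in the estimate of $T_2$, the part with $\chi_k$ is $O(\delta_m\sigma(B_m(z_0)))$. In the remaining part, the term containing $\sigma$ is $O(\sigma(B_m(z_0)\setminus F))$, because $|Z\cdot V'(Z)|\lesssim1$ and $\chi_k=1$ on $F$.

Near $\supp(1-\chi_{j+1})$ we have $g_k=g_{j+1}$ and $Z_k=Z_{j+1}$. So it remains to sum, over $m\le j<k$ and the points $z$ of level $j$, the quantities
\begin{equation}\label{e:frozen}
\langle Xg_{j+1},\ \psi_0\,\vp_{z,j}(1-\chi_{j+1})V'(Z_{j+1})\rangle.
\end{equation}
Since $0\le g_{j+1}\le1$, each is $O(s_j^{Q-1}/|Z_{z,j}|)=O(\sigma(B_j(z)))$. By (c), on the support of the test function $g_{j+1}$ is locally constant outside the slab $\{|\ell_{z,j}|\le C\delta_ms_j\}$. Hence \eqref{e:frozen} vanishes unless that support contains a point $\zeta$ of the slab.

In that case $\dist(\zeta,F)\ge s_{j+1}/20$. The ball $B'=B(\zeta,s_{j+1}/40)$ lies in $B_j(z)$, and $\sigma(B')\gtrsim\sigma(B_j(z))$ by (b) and \eqref{e:lower}, if $m$ is large. All points of $B'$ are at distance $\approx s_j$ from $F$. So these balls have bounded overlap, over all levels at once, and lie in $B_m(z_0)\setminus F$. The sum of the terms \eqref{e:frozen} is therefore $O(\sigma(B_m(z_0)\setminus F))$. Together with \eqref{e:I}, this bounds $\int\psi_0V(Z_k)\,d\sigma$ and proves \eqref{e:key}.

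\emph{Step 3: convergence.} Sum \eqref{e:key} over $z_0\in P_m$. The balls $B(z_0,s_m/10)$ cover $F$. The sum of the right hand sides tends to $0$ as $m\to\infty$, by (d) and because $F$ is closed. Thus $(\widehat Z_k)$ is Cauchy in measure on $F$ for the complete metric $|dZ|/|Z|$ on $\R^q\setminus\{0\}$. Call the limit $Z_\infty$. Letting $k\to\infty$, we get \eqref{e:key} with $Z_\infty$ in place of $\widehat Z_k$ and $2t$ in place of $t$ on the left.

By \eqref{e:mass}, $\sigma$ is doubling on small balls centred on $F$. So Lemma \ref{l:dyadic}(a) shows that $\sigma$-a.e.\ $z_0\in F$ is a density point of $F$, a point of approximate continuity of $Z_\infty$, and a Lebesgue point of every tail $\sum_{j\ge i}\bar\ve_j^2$. At such a point the right hand side of \eqref{e:key} is $o(\sigma(B_m(z_0)))$. Hence, for large $m$, some $\zeta$ satisfies both
\[
|Z_\infty(\zeta)-Z_{z_0,m}|<2t|Z_{z_0,m}|\quad\text{and}\quad|Z_\infty(\zeta)-Z_\infty(z_0)|<t|Z_\infty(z_0)|.
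\]
Since $t$ is arbitrary, $Z_{z_0,m}\to Z_\infty(z_0)$.
\end{proof}

\section{Background on H\"ormander operators}

In the coordinates $\Theta_{z,r}$ we have $r^2L=\LL+O(r)$, where $\LL=\sum_{i\ge1}Y_i^2+Y_0$. Both $\LL$ and $\LL^*$ are hypoelliptic \cite{H}. By the closed graph theorem, the derivatives of a solution of $\LL H=0$ are bounded on compact subsets by its $L^1$ norm. Rescaling this estimate gives the Liouville theorem: an entire solution whose integrals over balls grow polynomially is a polynomial. By Folland \cite[Theorem 2.1]{F}, $\LL^*$ has a fundamental solution $\Gamma$ which is smooth off the origin and homogeneous of degree $2-Q$.

For a function $v$ and a signed measure $\nu$, set
\begin{gather*}
S(v;z,r)=\avg_{B(z,r)}|v|,\qquad\ve(v;z,r)=\inf_{A\text{ affine at }z}\frac{S(v-A;z,r)}{S(v;z,r)},\\
\NN(\nu;z,r)=r^{2-Q}\sup_\psi\Bigl|\int\psi\,d\nu\Bigr|,
\end{gather*}
where $\psi$ is supported in $B(z,c_0r)$, $|\psi|\le1$, and $\psi$ is $r^{-1}$-Lipschitz. In this section $v$ and $v_j$ are integrable functions such that $Lv$ and $Lv_j$ are signed measures.

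\begin{lemma}\label{l:compact}
There is a neighbourhood $W$ of $0$ in $\G$ with the following property. If $r_j\to0$ and $S(v_j;z_j,r_j)+\NN(Lv_j;z_j,r_j)$ is bounded, then a subsequence of $v_j\circ\Theta_{z_j,r_j}^{-1}$ converges in $L^1(W)$. If also $\NN(Lv_j;z_j,r_j)\to0$, the limit solves $\LL H=0$.
\end{lemma}

\begin{proof}
Drop the index $j$. Let $\rho=tr$ with $t$ small, take $\chi\in C_c^\infty(\G)$ equal to $1$ near $0$, and put $K(x,\zeta)=\Gamma(\Theta_x(\zeta))\chi(\Theta_{x,\rho}(\zeta))$. Applying Theorem \ref{t:RS}(ii) on dyadic annuli about $x$, we find
\[
L^*K(x,\cdot)=J(x)\delta_x+\rho^{-Q}\beta(\Theta_{x,\rho}(\cdot))+R(x,\cdot).
\]
Here $\beta\in C_c^\infty(\G)$ is fixed, and $|R(x,\zeta)|\lesssim d(x,\zeta)^{1-Q}\mathbf 1_{\{d\le C\rho\}}$.

Let $\vp\in C_c^\infty(B(z,c_0r/2))$ with $|\vp|\le1$. The function $\Psi=\int K(x,\cdot)\vp(x)\,dx$ is smooth and supported in $B(z,c_0r)$. We have $|K|\lesssim d^{2-Q}$, $|XK|\lesssim d^{1-Q}$ and $|X_0K|\lesssim d^{-Q}$. So $|\Psi|\lesssim\rho^2$, and $\Psi$ has Lipschitz constant $\lesssim\rho$. Testing $Lv$ with $\Psi$ and taking the supremum over $\vp$ gives
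\[
r^{-Q}\int_{B(z,c_0r/2)}|v-M_\rho v|\lesssim t\,\bigl(\NN(Lv;z,r)+S(v;z,r)\bigr),
\]
where $M_\rho v(x)=-J(x)^{-1}\rho^{-Q}\int\beta(\Theta_{x,\rho}(\zeta))v(\zeta)\,d\zeta$.

For fixed $t$, the functions $M_\rho v$ are bounded and have Lipschitz constant $\le C_t/r$, because $\Theta_x(\zeta)=-\Theta_\zeta(x)$. Hence they are equicontinuous in the rescaled coordinates. Since $t$ is arbitrary, precompactness follows. The last assertion follows by passing to the limit in the weak form of the equation.
\end{proof}

\begin{lemma}\label{l:improve}
There are $\kappa\in(0,1/100)$ and $\ve_0>0$ such that, if $r$ is small and $\ve(v;z,r)\le\ve_0$, then $S(v;z,\kappa r)\approx S(v;z,r)$ and
\[
\ve(v;z,\kappa r)\le\frac12\,\ve(v;z,r)+C\Bigl(\frac{\NN(Lv;z,r)}{S(v;z,r)}+r\Bigr).
\]
\end{lemma}

\begin{proof}
There is $C_1$ such that, for each small $\kappa$, some $C_\kappa$ satisfies
\begin{equation}\label{e:camp}
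\inf_AS(v-A;z,\kappa r)\le C_1\kappa^2S(v;z,r)+C_\kappa\,\NN(Lv;z,r)\quad\text{for }r\le1/C_\kappa.
\end{equation}
Otherwise take counterexamples with $C_\kappa=j$ and $S(v_j;z_j,r_j)=1$. The left hand side is bounded, so $\NN(Lv_j;z_j,r_j)\to0$. Lemma \ref{l:compact} gives a limiting solution, whose derivatives near $0$ are bounded independently of $\kappa$. Then \eqref{e:taylor} gives a contradiction if $C_1$ is large.

Now let $A$ attain the infimum in $\ve(v;z,r)$, and write $S=S(v;z,r)$. By \eqref{e:affine}, $\|A\|_r\approx S$ and $\NN(LA;z,r)\lesssim rS$. Also $\|A\|_{\kappa r}\ge\kappa\|A\|_r$. Thus $S(v;z,\kappa r)\ge c_1\kappa S$, with $c_1$ independent of $\kappa$, provided $\ve_0$ is small in terms of $\kappa$. Apply \eqref{e:camp} to $v-A$, divide by $c_1\kappa S$, and choose $\kappa$ with $C_1\kappa/c_1\le1/2$.
\end{proof}

We fix this $\kappa$ for the rest of the paper.

\section{Blowups on the common part}

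Let $u^\pm$ be the lifts of the functions in Theorem \ref{t:main}. Put
\[
\sigma=\mu^++\mu^-,\qquad f=\frac{d\mu^+}{d\sigma},\qquad E=\{0<f<1\},\qquad S(z,r)=\avg_{B(z,r)}(u^++u^-).
\]
For $0<\lambda<1$ let $w_\lambda=(1-\lambda)u^+-\lambda u^-$. Then
\begin{equation}\label{e:w}
Lw_\lambda=(f-\lambda)\sigma,\qquad(w_\lambda)_+=(1-\lambda)u^+,\qquad(w_\lambda)_-=\lambda u^-.
\end{equation}
Testing with a cutoff gives
\begin{equation}\label{e:cacc}
\mu^\pm(B(z,r/2))\lesssim r^{-2}\int_{B(z,r)}u^\pm.
\end{equation}
By Lemma \ref{l:dyadic}(a), it follows that for $\sigma$-a.e.\ $z\in E$,
\begin{equation}\label{e:small}
\NN(Lw_{f(z)};z,r)\le r^{2-Q}\int_{B(z,c_0r)}|f-f(z)|\,d\sigma=o(S(z,r)).
\end{equation}
The goal of this section is the following result.

\begin{theorem}\label{t:blowup}
For $\sigma$-a.e.\ $z\in E$,
\[
\inf_{p\in\R^q}\ \avg_{B(z,r)}|w_{f(z)}-p\cdot y^z|=o(S(z,r))\qquad\text{as }r\to0.
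\]
\end{theorem}

We first find one nondegenerate blowup.

\begin{lemma}\label{l:one}
For $\sigma$-a.e.\ $z\in E$ there are $\rho_j\to0$ such that $w_{f(z)}\circ\Theta_{z,\rho_j}^{-1}/S(z,\rho_j)$ converges in $L^1_{\rm loc}(\G)$ to a polynomial $H$ with $\LL H=0$. Moreover, there is a point $\xi_0$ with $H(\xi_0)=0$ and $YH(\xi_0)\ne0$.
\end{lemma}

\begin{proof}
By a covering argument, the set where $\mu^\pm(B(z,2^{-k}))<2^{-k(Q+1/2)}$ has locally $\mu^\pm$-measure $O(2^{-k/2})$. So, for $\sigma$-a.e.\ $z\in E$, we have $\mu^\pm(B(z,r))\ge r^{Q+1}$ for all small $r$. Fix such a point at which \eqref{e:small} holds, and let $M^\pm(r)=\int_{B(z,r)}u^\pm$. By \eqref{e:cacc},
\[
M^+(r)M^-(r)\,r^{-2Q-7}\to\infty\qquad\text{as }r\to0.
\]
Fix a small $r_*>0$. We can choose $\rho_j\to0$ so that this function at $\rho_j$ is at least half of its supremum over $[\rho_j,r_*]$. Both $M^\pm$ are nondecreasing, and so
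\begin{equation}\label{e:growth}
M^\pm(R\rho_j)\le2R^{2Q+7}M^\pm(\rho_j)\qquad\text{for }1\le R\le r_*/\rho_j.
\end{equation}

Let $m_j^\pm=\avg_{B(z,\rho_j)}u^\pm$. Apply Lemma \ref{l:compact} with radii $R\rho_j$ for every $R$, using \eqref{e:cacc} and \eqref{e:growth}. Along a subsequence, $u^\pm\circ\Theta_{z,\rho_j}^{-1}/m_j^\pm$ converge in $L^1_{\rm loc}(\G)$ to functions $H^\pm\ge0$. Both are nonzero, both have polynomial growth, and $H^+H^-=0$. We may also assume that $m_j^+/S(z,\rho_j)\to a\in[0,1]$. The limit in the statement is then
\[
H=(1-f(z))\,a\,H^+-f(z)(1-a)H^-\not\equiv0.
\]
By \eqref{e:small} it solves $\LL H=0$, so it is a polynomial and is nonzero a.e. If $a=1$ this forces $H^-=0$, and if $a=0$ it forces $H^+=0$. Hence $0<a<1$, and $H$ changes sign.

Suppose that $YH=0$ on $\{H=0\}$. Then $Y_i(H_+)=\mathbf 1_{\{H>0\}}Y_iH$ is locally Lipschitz for $i\ge1$, and therefore $\LL(H_+)=\mathbf 1_{\{H>0\}}\LL H=0$. By the Liouville theorem $H_+$ is a polynomial. This is impossible, since $H$ changes sign.
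\end{proof}

\begin{lemma}\label{l:all}
For $\sigma$-a.e.\ $z\in E$, $\ve(w_{f(z)};z,r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Suppose not. By the theorems of Lusin and Egorov, there is a compact $F\subset E$ with $\sigma(F)>0$ on which the conclusion fails everywhere, $f$ is continuous, and \eqref{e:small} holds uniformly. Iterating Lemma \ref{l:improve}, we find $r_*>0$ with the following property. If $z\in F$ and $\ve(w_{f(z)};z,r)\le\ve_0$ for one $r<r_*$, then $\ve(w_{f(z)};z,\kappa^kr)\to0$. The averages $S$ at consecutive scales are comparable, so the limit would also be zero along all radii. Consequently
\begin{equation}\label{e:never}
\ve(w_{f(z)};z,r)>\ve_0\qquad\text{for all }z\in F\text{ and }r<r_*.
\end{equation}

Choose $z\in F$ for which Lemma \ref{l:one} holds and Lemma \ref{l:dyadic}(a) holds with $g=\mathbf 1_F$. Transport $\sigma$ by $\Theta_{z,\rho_j}$ and divide by $\rho_j^{Q-2}S(z,\rho_j)$. By \eqref{e:w}, these measures converge weakly to a positive multiple of $\LL(H_+)=\LL(H_-)$. The point $\xi_0$ is in the support of this limit, because $YH(\xi_0)\ne0$. The same rescalings of $\sigma|_{F^c}$ tend to zero. So there are $z_j\in F$ with $\Theta_{z,\rho_j}(z_j)\to\xi_0$, and then $f(z_j)\to f(z)$.

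Fix a small $t>0$ and apply \eqref{e:taylor} to $H\circ\Theta_{z,\rho_j}$ at $z_j$. This gives $A_j$, affine at $z_j$, such that
\[
\avg_{B(z_j,t\rho_j)}\Bigl|\frac{w_{f(z_j)}}{S(z,\rho_j)}-A_j\Bigr|\le Ct^2+o(1),\qquad\|A_j\|_{t\rho_j}\ge\frac t2\,|YH(\xi_0)|
\]
for large $j$, with $C$ independent of $t$. Hence $\limsup_j\ve(w_{f(z_j)};z_j,t\rho_j)\lesssim t$. For small $t$ this contradicts \eqref{e:never}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:blowup}]
Let $z$ satisfy both lemmas, and let $A_k=b_k+p_k\cdot y^z$ attain the infimum in $\ve(w_{f(z)};z,r_k)$. Then $\|A_k\|_{r_k}\approx S(z,r_k)\approx S(z,r_{k+1})$, and $\|A_{k+1}-A_k\|_{r_{k+1}}=o(S(z,r_k))$. The numbers $t_k=|b_k|/\|A_k\|_{r_k}\in[0,1]$ therefore satisfy
\[
t_{k+1}=\frac{t_k}{t_k+\kappa(1-t_k)}+o(1).
\]
The map on the right is increasing and strictly exceeds the identity on $(0,1)$. So either $t_k\to0$ or $t_k\to1$. In the second case $w_{f(z)}$ is within $o(S(z,r))$ of a constant, in the mean on $B(z,r)$, as $r\to0$. The polynomial $H$ of Lemma \ref{l:one} would then be constant, which it is not. Thus $t_k\to0$, and the theorem follows.
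\end{proof}

\section{The proof of Theorem \ref{t:main}}

\subsection{Convergence of the blowups}
Let $\eta_k$ and $\lambda_{z,k}$ be given by Lemma \ref{l:dyadic}(b) for $f$, and put $\eta_{z,k}=\inf_{B_k(z)}\eta_k$. Up to a $\sigma$-null set, $E$ is a countable union of compact sets $F$ on which $f$ is bounded away from $0$ and $1$, and on which the convergence in \eqref{e:small}, in Theorem \ref{t:blowup}, and in $\eta_k\to0$ is uniform. Fix such a set $F$. Constants may now depend on it, $z$ lies in $F$, and $k$ is large.

Suppose that $\lambda$ is close to $f(z)$ and that $A=|p|\,\ell$, where $\ell=b+e\cdot y^z$, $|e|=1$ and $|b|\le r$. Suppose also that $\avg_{B(z,r)}|w_\lambda-A|\lesssim\ve|p|r$, with $\ve\ge r$. By \eqref{e:w},
\[
\int\psi\,d\sigma=\int\Bigl(\frac{(w_\lambda)_+}{1-\lambda}+\frac{(w_\lambda)_-}\lambda\Bigr)L^*\psi.
\]
Replacing $w_\lambda$ by $A$ and using \eqref{e:flat}, we get, for $\psi$ adapted to $B(z,r)$,
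\begin{equation}\label{e:sigmaflat}
\Bigl|\int\psi\,d\sigma-\theta\int\psi\,d\nu_\ell\Bigr|\lesssim\ve\,\theta r^{Q-1},\qquad\theta=\frac{|p|}{\lambda(1-\lambda)}.
\end{equation}
Taking $\lambda=f(z)$ and using Theorem \ref{t:blowup}, we see that $\sigma(B(z,r))\approx r^{Q-2}S(z,r)$. In particular $\sigma$ is doubling on small balls centred on $F$.

Now test Lemma \ref{l:dyadic}(b) with a nonnegative cutoff. This shows that $\lambda_{z,k}\to f(z)$ uniformly on $F$. For neighbours, one cutoff adapted to $B_{k+1}(z')$ can be used in both inequalities, and we obtain
\begin{equation}\label{e:lambda}
|\lambda_{z,k}-\lambda_{z',k'}|\lesssim\eta_{z,k}+\eta_{z',k'}.
\end{equation}
The same lemma, with \eqref{e:w} and \eqref{e:cacc}, gives $\NN(Lw_{\lambda_{z,k}};z,r_k)\lesssim\eta_{z,k}S(z,r_k)$.

Define
\[
\ve_{z,k}=\ve(w_{\lambda_{z,k}};z,r_k)+\eta_{z,k}+r_k.
\]
Let $A_{z,k}=|p_{z,k}|\,\ell_{z,k}$ attain the infimum in the first term, with $p_{z,k}$ its slope, and define $\theta_{z,k}$ as in \eqref{e:sigmaflat}. We check the hypotheses of Theorem \ref{t:crit}.

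Condition (a) follows from the uniform convergence in Theorem \ref{t:blowup}, which also gives $r_k|p_{z,k}|\approx S(z,r_k)$. Condition (b) is \eqref{e:sigmaflat}. For (c), note that by \eqref{e:lambda} both $A$ and $A'$ approximate the same function $w_\lambda$ on $B_{k+1}(z')$, with mean error $O((\ve+\ve')S(z,r_k))$. Recentre $A$ at $z'$ and use \eqref{e:affine}. This gives $|p-p'|\lesssim(\ve+\ve')|p|$ and $|A-A'|\lesssim(\ve+\ve')|p|s_k$ on $B_k(z)$, which with \eqref{e:lambda} implies (c).

For (d), Lemma \ref{l:improve} and \eqref{e:lambda} give
\[
\ve_{z,k+1}\le\tfrac12\ve_{z,k}+C(\eta_{z,k}+\eta_{z,k+1}+r_k)
\]
for $k\ge k_0$, say. Since $B_k(z)\subset B_i(z)$ for $i\le k$, iteration yields
\begin{equation}\label{e:ebar}
\ve_{z,k}\le\bar\ve_k:=C\Bigl(2^{-k}+\sum_{i=k_0}^k2^{i-k}\eta_i\Bigr)\qquad\text{on }B_k(z).
\end{equation}
Lemma \ref{l:dyadic}(b) shows that $\sum_k\int\bar\ve_k^2\,d\sigma<\infty$.

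Theorem \ref{t:crit} now applies, and $p_{z,k}=\lambda_{z,k}(1-\lambda_{z,k})\theta_{z,k}e_{z,k}$ converges for $\sigma$-a.e.\ $z\in F$. We have proved the following. For $\sigma$-a.e.\ $z\in E$ there are $\lambda_k\to f(z)$, numbers $\ve_k\ge r_k$ with $\sum_k\ve_k^2<\infty$, and $A_k=b_k+p_k\cdot y^z$ such that
\begin{equation}\label{e:up}
\avg_{B(z,r_k)}|w_{\lambda_k}-A_k|\lesssim\ve_kr_k,\qquad b_k=o(r_k),\qquad p_k\to p\ne0.
\end{equation}

\subsection{Return to the original variables}\label{s:down}
We restore the tildes. Thus $\sigma$, $f$ and $E$ now refer to the measures in $U$. By Fubini's theorem, $\sigma$-a.e.\ $z\in E$ has a lift $\wt z$ at which \eqref{e:up} holds. Fix such a point; constants may depend on it. The vectors $X_i(z)$ may be linearly dependent, so we must check that $A_k$ is close to a function of $x$ alone.

Let $a\in\R^q$ be a unit vector with $\sum_ia_iX_i(z)=0$, and fix a small $t>0$. The point $\wt z'=\exp(tr_k\sum_ia_i\wt X_i)\wt z$ is another lift of $z$, and $y^{\wt z}(\wt z')=tr_ka$. The projection of $\Theta_{\wt z}^{-1}(\xi)$ to $U$ is $\exp(\sum_j\xi_jX_{[j]})z$, which does not depend on the lift. Hence
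\[
w_{\lambda_k}\circ\Theta_{\wt z'}^{-1}=w_{\lambda_k}\circ\Theta_{\wt z}^{-1}.
\]
It follows that both $A_k$ and $A_k'=b_k+p_k\cdot y^{\wt z'}$ approximate $w_{\lambda_k}$ on $\wt B(\wt z',tr_k)$ with mean error $O(\ve_kr_k)$. Recentring $A_k$ at $\wt z'$ and using \eqref{e:affine}, we get
\[
tr_k|p_k\cdot a|=|A_k(\wt z')-A_k'(\wt z')|\lesssim\ve_kr_k.
\]

The orthogonal complement of the set of such vectors $a$ is $\{X\ell(z):\ell\text{ linear}\}$. So there are linear functions $\ell_k\to\ell$ on $\R^n$ with $X\ell_k(z)=p_k+O(\ve_k)$ and $X\ell(z)=p$. By \eqref{e:taylor}, $A_k=b_k+\ell_k(x-z)+O(\ve_kr_k)$ on $\wt B(\wt z,r_k)$. Now \eqref{e:fiber} and \eqref{e:up} give
\begin{equation}\label{e:down}
\avg_{x\in B(z,r_k/C)}|w_{\lambda_k}(x)-b_k-\ell_k(x-z)|\lesssim\ve_kr_k.
\end{equation}
Taking positive and negative parts, we see that $z$ is a two-plane point, with $a^+=1/(1-f(z))$ and $a^-=1/f(z)$. Thus $\sigma(E\setminus\Sigma)=0$. Since $\mu^+\perp\mu^-$ off $E$, this proves (a). Also $\avg_{B(z,r)}(u^++u^-)\approx r$, so \eqref{e:down} shows that
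\begin{equation}\label{e:sq}
\int_0^{r_z}\alpha(z,r)^2\,\frac{dr}r\lesssim\sum_k\ve_k^2<\infty\qquad\text{for $\sigma$-a.e.\ }z\in E.
\end{equation}

\subsection{The set of two-plane points}
The set $\Sigma$ is Borel. Indeed, after fixing bounds on the parameters in \eqref{e:twoplane}, compactness allows one to express that condition using rational parameters and radii.

Let $z\in\Sigma$. By \eqref{e:fiber} and \eqref{e:taylor}, the expansion \eqref{e:twoplane} holds at any lift $\wt z$, with $X\ell(z)\cdot y^{\wt z}$ in place of $\ell(x-z)$. Testing with cutoffs and using \eqref{e:flat}--\eqref{e:lower}, we get $\wt\mu^\pm(\wt B(\wt z,r))\approx r^{Q-1}$. Therefore
\[
\mu^\pm(B(z,r))\approx|B(z,r)|/r\qquad\text{for small }r,
\]
with constants depending on $z$. Split $\Sigma$ into countably many Borel sets on which these constants and the range of $r$ are uniform. On each of them, the doubling of Lebesgue measure and the $5r$ covering lemma show that $\mu^+$, $\mu^-$ and $\HH$ are comparable. So the three measures are mutually absolutely continuous on $\Sigma$. In particular $\HH(\Sigma\setminus E)=0$, and (c) follows from \eqref{e:sq}.

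It remains to prove rectifiability. Fix $\tau>0$ and a compact set $K\subset U$. Normalize $|X\ell(z)|=2$ in \eqref{e:twoplane}, and approximate $\ell$ and $a^+$ by rational ones. We can then split $\Sigma\cap K$ into countably many sets $F$ with the following property. There are a linear $\ell$ and numbers $a,r_*>0$ such that $F$ has diameter less than $r_*$, $|X\ell|\ge1$ on $F$, and
\[
\avg_{x\in B(z,r)}|u^+(x)-a\,\ell(x-z)_+|\le\tau ar\qquad\text{for }z\in F,\ r\le2r_*.
\]
We may take $r_*$ as small as we like in terms of $\ell$.

Let $z,z'\in F$ with $\ell(z-z')\ge0$, and put $r=d(z,z')$. Flowing from $z$ in the direction $X\ell(z)$, we see that $B(z,r)\cap\{\ell(\cdot-z)>0\}$ contains a ball of radius $\gtrsim r$. On this ball, the approximations of $u^+$ centred at $z$ and at $z'$ differ by exactly $a\,\ell(z-z')$. Using the last estimate on $B(z,r)$ and on $B(z',2r)$, we get $\ell(z-z')\le C_K\tau r$. So $F$ is a $C_K\tau$-graph. This proves (b) and finishes the proof of Theorem \ref{t:main}.

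\section{Proof of Corollaries \ref{c:exit} and \ref{c:langevin}}

\begin{proof}[Proof of Corollary \ref{c:exit}]
Let $\mathcal A=\sum_{i\ge1}X_i^2+X_0$, let $\xi_t$ be the diffusion, and let $T^\pm$ be the minimum of its lifetime and its exit time from $\Omega^\pm$. For $\vp\in C_c^\infty(U)$, set equal to $0$ at the cemetery, define
\[
G^\pm(\vp)=\mathbb E_{x^\pm}\int_0^{T^\pm}e^{-t}\vp(\xi_t)\,dt,\qquad\mu^\pm(\vp)=\mathbb E_{x^\pm}\bigl[e^{-T^\pm}\vp(\xi_{T^\pm})\bigr].
\]
These are finite measures. The first is carried by $\Omega^\pm$, and the second is equivalent to $\omega^\pm$. Dynkin's formula gives $LG^\pm=\mu^\pm-\delta_{x^\pm}$ for $L=(\mathcal A-1)^*$.

This operator has the form required in Theorem \ref{t:main}, with the same $X_1,\dots,X_q$ and with drift $-X_0+2\sum_{i\ge1}(\operatorname{div}X_i)X_i$. The new fields satisfy H\"ormander's condition and define a locally comparable control distance. By hypoellipticity, $G^\pm$ is smooth in $\Omega^\pm\setminus\{x^\pm\}$. So in $U\setminus\{x^+,x^-\}$ it has an integrable density $u^\pm\ge0$ which vanishes outside $\Omega^\pm$.

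Apply Theorem \ref{t:main} in this open set, whose complement in $U$ is not charged by $\omega^\pm$. It only remains to check \eqref{e:half}, which also implies $\Sigma\subset\partial\Omega^+\cap\partial\Omega^-$. Let $z\in\Sigma$ and $t>0$. By \eqref{e:twoplane} and Chebyshev's inequality, the part of $B(z,r)\setminus\Omega^\pm$ where $\pm\ell(x-z)>tr$ has measure $o(|B(z,r)|)$. By \eqref{e:slab} and \eqref{e:fiber}, the part of $B(z,r)$ where $|\ell(x-z)|\le tr$ has measure $\lesssim(t+r)|B(z,r)|$. Let $r\to0$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:langevin}]
Here $X_i=\partial_{v_i}$ and $X_0=v\cdot\nabla_x+\Phi\cdot\nabla_v$, which satisfy H\"ormander's condition. Put $\Omega^\pm=O^\pm\times\R^q$. By Corollary \ref{c:exit}, it is enough to show that $\Sigma$ is empty.

Suppose that $z\in\Sigma$, and let $e=\nabla_v\ell/|\nabla_v\ell|$. Fix a small $t>0$. By \eqref{e:half}, the set $\Omega^-\cap B(z,tr)$ has measure $\gtrsim|B(z,r)|$ for small $r$. Its translate by $(0,re/2)$ still lies in $\Omega^-$, because $\Omega^-$ is invariant under translations in $v$. If $t$ is small enough, this translate also lies in $B(z,r)\cap\{\ell(\cdot-z)>0\}$. Since $\Omega^-$ is disjoint from $\Omega^+$, this contradicts \eqref{e:half}.
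\end{proof}

\end{document}
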